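# From Mean-Field to Short-Range Superconductivity: Long-Range Order of Lattice Fermions down to Zero Temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kac limit connects short-range models of lattice fermions with mean-field ones, but it does not tell whether a mean-field phase transition takes place at any finite range. We prove that it does for BCS superconductivity, including at zero temperature. For electrons with an arbitrary Fermi surface and an arbitrarily weak pair hopping of large but finite range, the ground state has off-diagonal long-range order in every dimension $d\geq 2$. For $d\geq3$, the same holds for one fixed Hamiltonian at all temperatures from zero up to any prescribed value below the BCS critical temperature. The gauge symmetry is spontaneously broken, and the order parameter and the symmetry-breaking states converge in the Kac limit to those of the BCS theory. The short-range part of the model need not be solvable. It may contain local spin-reflection-positive attractions of any strength, the only further hypothesis being that the corresponding mean-field model is superconducting.

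## 1 Introduction

The BCS theory [3] is exact for a mean-field Hamiltonian, in which a Cooper pair hops to every site of the crystal with the same amplitude. Realistic interactions are short-range. They allow gapless phase fluctuations, which the mean-field model ignores and which could destroy the order. Bru, de Siqueira Pedra and Rodrigues Alves [1] proved that equilibrium states of short-range models approach mean-field ones in the Kac limit. They proposed this as a route to phase transitions at large finite range, and stressed that convergence alone does not give such transitions. The aim of this paper is to take that step for superconductivity.

The following example shows what is obtained.

**Notation.** $\Lambda_L\doteq\{-L,\dots,L\}^d$ is seen as a torus, and $|x|$ is the maximum norm. The fermionic annihilation operators are $a_{x,\mathrm s}$, with $\mathrm s\in\{\uparrow,\downarrow\}$, and $b_x\doteq a_{x,\downarrow}a_{x,\uparrow}$ annihilates a pair. The temperature is $T=\beta^{-1}\geq0$.

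**Short-range model.** Given a hopping function $h$, which includes the chemical potential, and a compactly supported function $f\geq0$, consider
$$
\sum_{x,y\in\Lambda_L,\ \mathrm s}h(x-y)\,a^*_{x,\mathrm s}a_{y,\mathrm s}-\sum_{x,y\in\Lambda_L}\gamma^df(\gamma(x-y))\,b_x^*b_y . \tag{1}
$$
This is the attractive model of [1, Section 6]. For fixed $\gamma\in(0,1)$, it is translation-invariant, has finite range and conserves the particle number.

**Mean-field model.** Replacing $\gamma^df(\gamma(x-y))$ by $\lambda/|\Lambda_L|$, where $\lambda\doteq\int f$, gives the reduced BCS Hamiltonian. If there is a Fermi surface, this model is superconducting for every $\lambda>0$ below a temperature $T_c>0$.

**Finite range.** We prove that, for any $T_0<T_c$, there are $\gamma_0,c>0$ such that the Gibbs states of (1) satisfy
$$
\langle b_x^*b_y\rangle\geq c\qquad\text{for all }x,y\in\Lambda_L ,
$$
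for every fixed $\gamma<\gamma_0$ and all large $L$. This holds at $T=0$ if $d\geq2$, and at all $T\in[0,T_0]$ if $d\geq3$. It is off-diagonal long-range order (ODLRO) in the sense of Yang [4]. In the remaining case $d=2$, $T>0$, such order is excluded by the Hohenberg–Mermin–Wagner theorem, see [14].

The Kac limit of the free energy goes back to Lebowitz and Penrose [5] and, for quantum systems, to Lieb [6]. Phase transitions at finite range were later established for classical models [7, 8, 9], by contour methods that do not address a continuous symmetry. Mastropietro [10] constructed the superconducting state for an interaction that has finite range in imaginary time but is mean-field in space.

For short-range fermionic Hamiltonians, the proofs of ODLRO known to us use special lattices, exact solutions or strong coupling. Shen and Qiu [12] treat Hubbard models with sublattices of unequal size. Koma [11] uses a reflection-positive hopping term and strong pairing in $d\geq3$. Recently, Mishra and Senthilkumar [13] obtained ground-state ODLRO for the half-filled attractive Hubbard model at strong coupling in $d\geq2$, starting from a Heisenberg model. We know of no earlier proof of ground-state superconductivity, in any dimension, for a finite-range interaction of arbitrarily small strength acting on a general Fermi surface.

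We do not expand around the BCS state. Lieb's spin-reflection positivity [15] turns the Dyson series into a probability measure on pair hops. We then reconnect hops along a random route in space-time and apply a second moment bound. The use of unpredictable routes is due to Benjamini, Pemantle and Peres [16] and Häggström and Mossel [17], and its application to long-range order to Abbe et al. [18] and Garban and Spencer [19]. The closest precedent is OpenAI's work on the dilute Bose gas [20], where Brownian trajectories are reconnected along routes that avoid defective cells.

Fermionic weights are non-local, so that changing a few hops may affect the weight in an uncontrolled way. The main new ingredient here is an expansion in which most hops of a certain type can be reconnected and displaced in time with **exactly** the same weight (Section 5.2). This displacement supplies the third dimension when $d=2$. The second ingredient is a space-time Peierls estimate that is uniform in the temperature and follows from the mean-field condensation energy alone (Sections 5.1 and 5.3).

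Sections 2–4 present the setting. Section 5 contains the main results, Theorems 5.6 and 5.7. Section 6 applies them to the model (1) and to Hubbard attractions. The probabilistic estimates, which do not refer to fermions, are proved in the appendix.

**Remark 1.1 (Scope).** The threshold $\gamma_0$ depends on the coupling, so the weakly attractive Hubbard model without Kac term is not covered. Neither is the Kac repulsion of [1], which destroys the positivity we use. We prove ODLRO for periodic Gibbs states and ground states, and deduce the existence of symmetry-breaking equilibrium states. We do not classify all equilibrium states at fixed $\gamma$.

## 2 Algebraic Formulation of Lattice Fermion Systems

### 2.1 Translation-Invariant States

The facts of this subsection can be found in [2] and are summarized in [1]. Let $\mathcal U$ be the CAR algebra over $\mathbb Z^d\times\{\uparrow,\downarrow\}$, with translations $\alpha_x$. The translation-invariant states form a weak$^*$-compact convex set $E_1$, whose extreme points are the ergodic states. Every state in a closed face of $E_1$ is the barycenter of a probability measure on the ergodic states of that face. The entropy density $\mathfrak s:E_1\to[0,\ln4]$ is affine and upper semicontinuous.

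Write $|A|^2\doteq A^*A$ and $B_X\doteq|X|^{-1}\sum_{x\in X}b_x$. If $\pi$ is the ergodic decomposition of $\rho\in E_1$, the mean ergodic theorem gives, along growing cubes $\Lambda$,
$$
\lim_\Lambda\rho(|B_\Lambda|^{2j})=\int|\hat\rho(b_0)|^{2j}\,\pi(\mathrm d\hat\rho),\qquad j=1,2. \tag{2}
$$
For $j=1$ this limit is the space-averaging functional $\Delta(\rho)$. It is affine, upper semicontinuous and at least $|\rho(b_0)|^2$. Let $\mu_\rho$ be the positive measure on the torus $[-\pi,\pi)^d$ with $\rho(b_0^*b_x)=\int\mathrm e^{ip\cdot x}\mu_\rho(\mathrm dp)$. It has mass at most one, and $\Delta(\rho)=\mu_\rho(\{0\})$.

### 2.2 Spin-Reflection Positivity

Let $\vartheta$ be the antilinear $*$-automorphism exchanging $a_{x,\uparrow}$ and $a_{x,\downarrow}$. In a finite volume, let $\mathcal P$ be the closed convex cone generated by the elements $A\vartheta(A)$, where $A$ is an even polynomial in the spin-up operators. Such an $A$ commutes with all spin-down operators, and the normalized trace of $A\vartheta(A)$ is the squared modulus of that of $A$. Hence
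$$
\mathcal P\mathcal P\subseteq\mathcal P\qquad\text{and}\qquad\operatorname{Tr}O\geq0\quad\text{for }O\in\mathcal P. \tag{3}
$$

For a real unit vector $\psi$, put $a_{\mathrm s}(\psi)\doteq\sum_x\psi(x)a_{x,\mathrm s}$ and $b(\psi)\doteq a_\downarrow(\psi)a_\uparrow(\psi)$. With $A_{\psi\varphi}\doteq a_\uparrow(\psi)^*a_\uparrow(\varphi)$ and $n_{x,\mathrm s}\doteq a_{x,\mathrm s}^*a_{x,\mathrm s}$, we have
$$
b(\psi)^*b(\varphi)=A_{\psi\varphi}\vartheta(A_{\psi\varphi})\in\mathcal P,\qquad b_xb_x^*+b_x^*b_x-\tfrac12=\tfrac12(1-2n_{x,\uparrow})(1-2n_{x,\downarrow})\in\mathcal P. \tag{4}
$$
If $\psi$ runs through a real orthonormal basis of $\ell^2(X)$, then
$$
\sum_\psi b(\psi)=\sum_{x\in X}b_x. \tag{5}
$$

### 2.3 Trace Inequalities

For a self-adjoint matrix $H$ and $T>0$, let $Z\doteq\operatorname{Tr}\mathrm e^{-\beta H}$, let $F(H)\doteq-T\ln Z$, and let $\langle\cdot\rangle_H$ be the Gibbs state. The Peierls–Bogoliubov inequality reads
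$$
\langle V\rangle_{H+V}\leq F(H+V)-F(H)\leq\langle V\rangle_H,\qquad V=V^*. \tag{6}
$$
If $s_i\geq0$ and $\sum_is_i=\beta$, Hölder's inequality for Schatten norms gives
$$
\big|\operatorname{Tr}(\mathrm e^{-s_0H}O_1\mathrm e^{-s_1H}\cdots O_n\mathrm e^{-s_nH})\big|\leq Z\prod_i\|O_i\|. \tag{7}
$$
For arbitrary matrices $H_i$, it also gives
$$
\Big|\operatorname{Tr}\prod_i\mathrm e^{-s_iH_i}\Big|\leq\exp\Big(-\sum_is_iF(\operatorname{Re}H_i)\Big). \tag{8}
$$
To obtain (8), first apply the Lie product formula, in which the imaginary parts contribute unitary factors.

## 3 Short-Range Models

### 3.1 Hamiltonians

Fix $d\geq2$ and the following objects:

- a real, even, finitely supported function $h$ on $\mathbb Z^d$;
- a local, self-adjoint, gauge-invariant element $P\in\mathcal P$;
- a continuous, even, compactly supported function $f\geq0$ on $\mathbb R^d$ with $f(0)>0$.

Let $\lambda\doteq\int f$ and $J_\gamma(x)\doteq\gamma^df(\gamma x)$. On the torus $\Lambda_L$, with $L$ large compared with all ranges, define
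$$
H^0\doteq\sum_{x,y,\mathrm s}h(x-y)a^*_{x,\mathrm s}a_{y,\mathrm s}-\sum_x\alpha_x(P),\qquad H\doteq H^0-\sum_{x,y}J_\gamma(x-y)b_x^*b_y. \tag{9}
$$
The choice $P=0$ gives (1). The choice $P=Un_{0,\uparrow}n_{0,\downarrow}$, $U\geq0$, adds a Hubbard attraction.

We write $\langle\cdot\rangle$ for the Gibbs state of $H$. At $T=0$ it is defined as the limit $T\to0^+$ at fixed $L$, that is, as the normalized trace over the ground-state space.

### 3.2 Equilibrium States

Let $\mathfrak e^0$ be the energy density functional of $H^0$, and let $\hat J_\gamma(p)\doteq\sum_xJ_\gamma(x)\mathrm e^{ip\cdot x}$. The free energy densities of $H^0$ and $H$ are
$$
\mathfrak f_T^0\doteq\mathfrak e^0-T\mathfrak s,\qquad\mathfrak f_{T,\gamma}(\rho)\doteq\mathfrak f^0_T(\rho)-\int\hat J_\gamma\,\mathrm d\mu_\rho .
$$
The equilibrium states of the short-range model are the minimizers of $\mathfrak f_{T,\gamma}$ on $E_1$. They form a closed face $\mathit M_{T,\gamma}$, which is invariant under gauge transformations.

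Every accumulation point of $\langle\cdot\rangle$ as $L\to\infty$ belongs to $\mathit M_{T,\gamma}$. For $T>0$ this is [2, Theorem 3.13]. For $T=0$ it holds because the ground-state energy per site tends to the minimal energy density.

## 4 Mean-Field Models

### 4.1 Condensation Energy

The mean-field free energy density is $\mathfrak f_T^\sharp\doteq\mathfrak f_T^0-\lambda\Delta$. It is affine and lower semicontinuous, so its minimizers form a closed face $\Omega_T$ of $E_1$.

**Definition 4.1 (Mean-field superconductivity).** The condensation energy is
$$
\mathfrak g(T)\doteq\min\mathfrak f_T^0-\min\mathfrak f_T^\sharp\geq0 .
$$
The mean-field model is *superconducting* at temperature $T$ if $\mathfrak g(T)>0$. It has a *unique amplitude* $m$ if $|\omega(b_0)|=m$ for all ergodic $\omega\in\Omega_T$.

The condition $\mathfrak g(T)>0$ says exactly that $\Delta(\omega)>0$ for every $\omega\in\Omega_T$. The function $\mathfrak g$ is Lipschitz continuous on $[0,\infty)$, because $\mathfrak s$ is bounded.

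### 4.2 Kac Limit of Equilibrium States

We have
$$
\lim_{\gamma\to0^+}\ \sup_{p\in[-\pi,\pi]^d}|\hat J_\gamma(p)-\hat f(p/\gamma)|=0. \tag{10}
$$
For smooth $f$ this follows from the Poisson summation formula, and in general by uniform approximation. In particular,
$$
\lim_{\gamma\to0^+}\mathfrak f_{T,\gamma}(\rho)=\mathfrak f_T^\sharp(\rho),\qquad\rho\in E_1. \tag{11}
$$

Fix $R_f>0$ such that $f>0$ on $\{|x|\leq2R_f\}$. From now on, $\ell$ is an integer with
$$
R_f/2\leq\gamma\ell\leq R_f,\qquad\text{and}\qquad N\doteq\ell^d .
$$
A *cell* is a cube $X$ of side $\ell$. The cells $X\pm\ell\mathbf e_i$ are *adjacent* to $X$.

Part (i) of the next lemma is the convergence theorem of [1] for attractive interactions, in the form we need, which includes $T=0$.

**Lemma 4.2 (Kac limit on the scale of cells).** Fix $T\geq0$, let $\omega_\gamma\in\mathit M_{T,\gamma}$, and let $\gamma\to0^+$.

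(i) All accumulation points of $(\omega_\gamma)$ belong to $\Omega_T$.

(ii) If the mean-field model has a unique amplitude $m$, then, for cells $X$,
$$
\lim\omega_\gamma(B_X^*B_{X+\ell\mathbf e_1})=m^2,\qquad\limsup\omega_\gamma(|B_X|^4)\leq m^4 .
$$

*Proof.* By compactness we may assume that $\omega_\gamma\to\omega$. Then $\mu_\gamma\doteq\mu_{\omega_\gamma}$ converges weakly to $\mu_\omega$. Together with (10), this gives
$$
\limsup\mu_\gamma(|p|\leq\sqrt\gamma)\leq\Delta(\omega),\qquad\int\hat J_\gamma\,\mathrm d\mu_\gamma=\int_{|p|\leq\sqrt\gamma}\hat f(p/\gamma)\,\mu_\gamma(\mathrm dp)+o(1). \tag{12}
$$
Since $\hat f\leq\lambda$, we get from (11), (12) and lower semicontinuity that
$$
\min\mathfrak f^\sharp_T\geq\limsup\mathfrak f_{T,\gamma}(\omega_\gamma)\geq\mathfrak f_T^0(\omega)-\liminf\int\hat J_\gamma\,\mathrm d\mu_\gamma\geq\mathfrak f_T^\sharp(\omega).
$$
This proves (i) and shows that $\int\hat J_\gamma\,\mathrm d\mu_\gamma\to\lambda\Delta(\omega)$.

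In case (ii), $\Delta(\omega)=m^2$ by (2). For each $\theta>0$ we have $\sup_{|p|\geq\theta}|\hat f(p)|<\lambda$. Hence (12) forces both $\mu_\gamma(|p|\leq\theta\gamma)$ and $\mu_\gamma(|p|\leq\sqrt\gamma)$ to tend to $m^2$. Now
$$
\omega_\gamma(B_X^*B_{X+\ell\mathbf e_1})=\int\Big|N^{-1}\sum_{x\in X}\mathrm e^{ip\cdot x}\Big|^2\mathrm e^{i\ell p_1}\mu_\gamma(\mathrm dp).
$$
The integrand is bounded by one, equals $1+O(\theta)$ for $|p|\leq\theta\gamma$, and tends uniformly to zero for $|p|\geq\sqrt\gamma$. The first limit follows.

For the second one, tile $X$, up to a vanishing fraction, by disjoint translates of a fixed cube $\Lambda$, and let $B_i$ be the corresponding averages. For four distinct indices, the Cauchy–Schwarz inequality and translation invariance give
$$
|\omega_\gamma(B_i^*B_jB_k^*B_l)|\leq\omega_\gamma(|B_i|^2|B_k|^2)^{1/2}\omega_\gamma(|B_j|^2|B_l|^2)^{1/2}\leq\omega_\gamma(|B_\Lambda|^4).
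$$
The other index choices form a vanishing fraction. Thus $\limsup\omega_\gamma(|B_X|^4)\leq\omega(|B_\Lambda|^4)$. By (2), the right-hand side tends to $m^4$ as $\Lambda$ grows. ∎

## 5 From Mean-Field to Short-Range Superconductivity

In this section, $\mathcal I\subset[0,\infty)$ is a compact set of temperatures on which $\mathfrak g\geq\mathfrak g_0>0$. Up to and including Proposition 5.5, we take $T\in\mathcal I\setminus\{0\}$. We always assume that $L\geq L_0(\gamma)$ is large.

Unless stated otherwise, constants depend only on $d,h,P,f,\mathcal I$. The symbol $o(1)$ refers to $\gamma\to0^+$, uniformly in $T$ and $L$. We fix a constant $\kappa\in(0,1)$ so small that
$$
5^d\kappa\leq\mathfrak g_0/8\qquad\text{and}\qquad J_\gamma(x)\geq3\kappa/N\quad\text{for }|x|\leq2\ell. \tag{13}
$$

### 5.1 Order on the Kac Scale

We first show that every cell is ordered, even if the pair hopping is weakened in an arbitrary spatial pattern.

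**Definition 5.1 (Admissible couplings).** A symmetric function $J$ on $\Lambda_L^2$ is *admissible* if
$$
J_\gamma(x-y)-\frac\kappa N\mathbf 1[|x-y|\leq2\ell]\leq J(x,y)\leq J_\gamma(x-y).
$$
We put $H_J\doteq H^0-\sum_{x,y}J(x,y)b_x^*b_y$ and $g_J(X,Y)\doteq\langle B_X^*B_Y\rangle_{H_J}$. For the Hamiltonian $H$ itself we write $g(X,Y)$.

Since $h$ is real, the exponentials of the kinetic term belong to $\mathcal P$. By (3), (4) and the Dyson series, $\mathrm e^{-tH_J}\in\mathcal P$ for $t\geq0$. Hence $\langle\cdot\rangle_{H_J}$ is nonnegative on $\mathcal P$, and $g_J$ is symmetric with values in $[0,1]$.

**Lemma 5.1 (Harnack inequality).** There is $c_1>0$ with the following property. Let $J$ be admissible, let $X$ be a cell, and let $z$ be within distance $2\ell$ of every site of $X$. Then, for every nonempty $Y\subseteq\Lambda_L$,
$$
g_J(z,Y)\geq c_1\big(g_J(X,Y)-2/N\big)_+^2 .
$$

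*Proof.* By Jensen's inequality, it suffices to take $Y=\{y\}$ with $q\doteq g_J(X,y)-2/N>0$. If $y=z$, the claim follows from the Cauchy–Schwarz inequality.

Let $y\neq z$, $A\doteq b_z^*b_y$ and $A'\doteq B_X^*b_z$. For $0<t\leq\beta/2$, put $H_s\doteq H_J+(1-s)\kappa A'$ and
$$
\phi(s)\doteq Z^{-1}\operatorname{Tr}\big(\mathrm e^{-(\beta-2t)H_J}\mathrm e^{-tH_s}A\,\mathrm e^{-tH_s}\big),
$$
where $Z=\operatorname{Tr}\mathrm e^{-\beta H_J}$. Then $\phi(1)=g_J(z,y)$. Since $J(x,z)\geq\kappa/N$ for $x\in X$, the Dyson series shows that $\phi$ is a power series in $s$ with nonnegative coefficients. The Cauchy–Schwarz inequality therefore gives
$$
\phi'(1)^2\leq\phi(1)\big(\phi'(1)+\phi''(1)\big). \tag{14}
$$

By (7), $\phi''(1)\leq(2\kappa t)^2$. Since $\|[H_J,A']\|\leq C$, (7) also yields
$$
\phi'(1)=\frac\kappa Z\int_0^t\operatorname{Tr}\Big(\mathrm e^{-(\beta-s)H_J}\big(A'\mathrm e^{-sH_J}A+A\,\mathrm e^{-sH_J}A'\big)\Big)\mathrm ds\geq\kappa t\big(\langle A'A+AA'\rangle_{H_J}-Ct\big).
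$$
In $A'A+AA'$, a site $x\in X\setminus\{y,z\}$ contributes $N^{-1}b_x^*b_y(b_zb_z^*+b_z^*b_z)$. The remaining contributions lie in $\mathcal P$. So $\langle A'A+AA'\rangle_{H_J}\geq q/2$, by (4).

Take $t=cq$ with a small constant $c$. This is allowed because $\beta$ is bounded below on $\mathcal I$. Then $\phi'(1)\geq\kappa cq^2/4$ and $\phi''(1)\leq16\kappa c\,\phi'(1)$, and the assertion follows from (14). ∎

**Proposition 5.2 (Uniform local order).** There is $c_*>0$ such that $g_J(X,Y)\geq c_*$ for all small $\gamma$, all admissible $J$ and all adjacent cells $X,Y$.

*Proof.* Let $\Lambda$ be a cube consisting of $M^d$ cells, among them $X$ and $Y$. Put $V\doteq\sum_{x,y\in\Lambda}J(x,y)b_x^*b_y$. All ranges are at most $C\ell$, so the terms of $H_J$ that couple $\Lambda$ to its complement have total norm at most $C|\Lambda|/M$. Let $H^0_\Lambda$ be the part of $H^0$ supported in $\Lambda$, and let $F_\Lambda$ be the free energy on the Fock space of $\Lambda$. By (6),
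$$
\langle V\rangle_{H_J}\geq F(H_J+V)-F(H_J)\geq F_\Lambda(H_\Lambda^0)-F_\Lambda(H_\Lambda^0-V)-C|\Lambda|/M .
$$

By the variational principle [2, Theorem 2.12], $F_\Lambda(H_\Lambda^0)/|\Lambda|=\min\mathfrak f_T^0+o(1)$. The error is uniform in $T$, because both sides are Lipschitz in $T$ with constant $\ln4$.

For the same reason, there is a finite subset of $E_1$ which contains, for each $T\in\mathcal I$, a state $\rho$ with $\mathfrak f_T^\sharp(\rho)\leq\min\mathfrak f_T^\sharp+\mathfrak g_0/8$. We use its restriction to $\Lambda$ as a trial state. By (11) and admissibility,
$$
F_\Lambda(H^0_\Lambda-V)/|\Lambda|\leq\mathfrak f_T^\sharp(\rho)+5^d\kappa+C/M+o(1).
$$
For a large constant $M$ and all small $\gamma$, we conclude that $\langle V\rangle_{H_J}\geq\mathfrak g_0M^dN/2$.

On the other hand, $J\leq C/N$, so that $\langle V\rangle_{H_J}\leq CN\sum g_J(X',Y')$, where the sum runs over pairs of the $M^d$ cells. Hence $g_J(X',Y')\geq cM^{-d}$ for some pair. By Lemma 5.1, a lower bound $q\geq4/N$ becomes $c_1q^2/4$ when either argument is moved to an adjacent cell. At most $2dM$ such moves lead from $(X',Y')$ to $(X,Y)$. ∎

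### 5.2 Space-Time Expansion with Exchangeable Pair Hops

The expansion depends on two further parameters, $K\geq1$ and an integer $r$ larger than the range of $h$. They will be chosen in this order, and before $\gamma$. We take for $\ell$ the largest multiple of $r$ not exceeding $R_f/\gamma$, and we put
$$
\tau\doteq\frac K{\kappa N}.
$$
Thus $\tau\to0$ and $\ell/r\to\infty$ as $\gamma\to0^+$.

**The space-time graph.** Let $D\doteq\max\{d,3\}$. A lattice point is *even* or *odd* according to the sum of its coordinates. To $w\in\mathbb Z^D$ we assign $\mathsf c(w)\in\mathbb Z^d$ and $\mathsf j(w)\in\mathbb Z$ as follows:

- if $d\geq3$, then $\mathsf c(w)\doteq w$, and $\mathsf j(w)$ is $0$ for even $w$ and $1$ for odd $w$;
- if $d=2$, then $\mathsf c(w)\doteq(w_1+w_2,\,w_3)$ and $\mathsf j(w)\doteq w_1-w_2+w_3$.

The cell and the *window* of $w$ are
$$
X_w\doteq\ell\,\mathsf c(w)+\{0,\dots,\ell-1\}^d,\qquad I_w\doteq\big[(\mathsf j(w)-1)\tau,\ (\mathsf j(w)+1)\tau\big).
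$$
In both cases the following properties hold.

- **(G1)** If $e=\{u,v\}$ is a nearest-neighbor edge, then $X_u$ and $X_v$ are adjacent, and $I_e\doteq I_u\cap I_v$ has the form $[i\tau,(i+1)\tau)$.
- **(G2)** Distinct vertices with the same cell have disjoint windows.
- **(G3)** For each $\mathsf c\in\mathbb Z^d$, exactly one $w$ satisfies $\mathsf c(w)=\mathsf c$ and $0\in I_w$. It has the parity of $\mathsf c$.

Let $\mathbb V$ be the finite set of all $w$ with $X_w\subseteq\{-L,\dots,L\}^d$ and $I_w\subseteq[-\beta/2,\beta/2]$. Edges are nearest-neighbor pairs in $\mathbb V$. Choose reference times $t_w\in I_w$, with $t_w=0$ whenever $0\in I_w$.

**Orbitals.** Divide the cells $X_w$, $w\in\mathbb V$, into cubes of side $r$, called *blocks*. Each remaining site of $\Lambda_L$ is a block by itself. In each block, choose a real orthonormal eigenbasis of the restriction of the matrix $h(x-y)$. These vectors $\psi$ are the *orbitals*, and $E_\psi$ are their eigenvalues. Put
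$$
H_{\mathrm{bl}}\doteq\sum_{\psi,\mathrm s}E_\psi\,a_{\mathrm s}(\psi)^*a_{\mathrm s}(\psi).
$$
Two distinct blocks are *neighbors* if their distance is at most the range of $h$. With $h_{\psi\varphi}\doteq\sum_{x,y}\psi(x)h(x-y)\varphi(y)$, the kinetic term equals
$$
H_{\mathrm{bl}}+\sum h_{\psi\varphi}\big(A_{\psi\varphi}+\vartheta(A_{\psi\varphi})\big),
$$
where the sum runs over ordered pairs of orbitals in neighboring blocks.

**Decomposition of the Hamiltonian.** For each $t\in[-\beta/2,\beta/2]$, we write
$$
H=H_{\mathrm{bl}}+\text{const}-\sum_jO_j(t),\qquad O_j(t)\in\mathcal P, \tag{15}
$$
with a constant independent of $t$ and with terms of five types.

(a) *Links.* For each edge $e=\{u,v\}$ with $u$ even and $t\in I_e$, and for orbitals $\psi$ in $X_u$ and $\varphi$ in $X_v$, the term
$$
\frac\kappa N\varrho\;b(\psi)^*b(\varphi),\qquad\varrho\doteq\exp\big(-2E_\psi(t-t_u)+2E_\varphi(t-t_v)\big).
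$$
Here $\varrho=1+O(\tau)$, so $\varrho\in[1/2,2]$ for small $\gamma$.

(b) For the same indices, the term $\frac\kappa N(2-\varrho)\,b(\psi)^*b(\varphi)$.

(c) For each ordered pair of orbitals in neighboring blocks, the term $\frac N\kappa A\vartheta(A)$ with $A\doteq h_{\psi\varphi}-\frac\kappa NA_{\psi\varphi}$. It equals
$$
\frac N\kappa h_{\psi\varphi}^2-h_{\psi\varphi}\big(A_{\psi\varphi}+\vartheta(A_{\psi\varphi})\big)+\frac\kappa Nb(\psi)^*b(\varphi).
$$

(d) The remaining pair hoppings $J'_t(x,y)\,b_x^*b_y$.

(e) The terms $\alpha_x(P)$.

By (5) and (G2), the pair hoppings contained in (a)–(c) add up to couplings of size at most $3\kappa/N$ between sites at distance at most $2\ell$. By (13), the identity (15) therefore holds with $0\leq J'_t\leq J_\gamma$.

The *support* of a term of type (a)–(c) is $\{\psi,\varphi\}$. For types (d) and (e), it consists of all orbitals of the blocks on which the term acts. A term commutes with $b(\psi)$ and $b(\psi)^*$ whenever $\psi$ is not in its support.

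**The probability measure.** An *event* is a pair $(j,t)$, and a *configuration* is a finite set of events with times $t_1<\dots<t_n$. Put $\hat O_j(t)\doteq\mathrm e^{tH_{\mathrm{bl}}}O_j(t)\mathrm e^{-tH_{\mathrm{bl}}}$, which has the same support as $O_j(t)$. Up to a constant factor, the Dyson series of $Z=\operatorname{Tr}\mathrm e^{-\beta H}$ is the sum and integral of the weights
$$
\operatorname{Tr}\big(\mathrm e^{-\beta H_{\mathrm{bl}}}\hat O_{j_n}(t_n)\cdots\hat O_{j_1}(t_1)\big)\,\mathrm dt_1\cdots\mathrm dt_n. \tag{16}
$$
These weights are nonnegative by (3). After normalization they define a probability measure $\mathbb P$.

Summing over all other events shows that the correlation density of $n$ distinct events is
$$
Z^{-1}\operatorname{Tr}\big(\mathrm e^{-(\beta-t_n+t_1)H}O_{j_n}(t_n)\,\mathrm e^{-(t_n-t_{n-1})H}\cdots O_{j_1}(t_1)\big)\leq\prod_i\|O_{j_i}(t_i)\|, \tag{17}
$$
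where the bound is (7).

A link as in (a) has the two *ends* $(u,\psi)$ and $(v,\varphi)$. An end $(w,\psi)$ is *obstructed* by any other event whose time lies in $I_w$ and whose support contains $\psi$. A link is *free* if neither of its ends is obstructed. Let $\bar n_e$ be the number of links on the edge $e$, and let $n_e$ be the number of free ones.

A family $n=(n_e)$ of nonnegative integers is called a *current*. We write $n!\doteq\prod_en_e!$ and $(\partial n)_w\doteq\sum_{e\ni w}n_e$, and $\mathbf 1_w$ is the indicator function of a vertex $w$.

**Proposition 5.3 (Random current representation).** There is a function $W:\mathbb N_0^{\mathbb V}\to[0,\infty)$ such that the current of free links has the law
$$
\mathbb P(n)=W(\partial n)/n!\,.
$$
Moreover, if $u\in\mathbb V$ is even, $v\in\mathbb V$ is odd and $0\in I_u\cap I_v$, then
$$
K\,g(X_u,X_v)\geq G(u,v)\doteq\sum_n\frac{W(\partial n+\mathbf 1_u+\mathbf 1_v)}{n!}. \tag{18}
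$$

*Proof.* The *skeleton* $\xi$ of a configuration consists of all events other than free links, together with the set of ends of the free links. Let $\mathbf d_w$ be the number of these ends at $w$, and let $|\mathbf d|\doteq\sum_w\mathbf d_w$.

*Step 1: Configurations with a given skeleton.* By (G2), one link obstructs another if and only if they share an end. This relation is symmetric and does not involve their times. In particular, a free link obstructs no other link.

Now match the free ends of $\xi$ in any way along edges of $\mathbb V$, and give each new link on $e$ any time in $I_e$. The new links are free, and the other links remain obstructed. So the skeleton is unchanged, and every configuration with skeleton $\xi$ arises exactly once in this way.

*Step 2: They all have the same weight.* By the choice of $\varrho$, a link enters (16) as
$$
\frac\kappa N\big(\mathrm e^{2t_uE_\psi}b(\psi)^*\big)\big(\mathrm e^{-2t_vE_\varphi}b(\varphi)\big).
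$$
Each bracket depends only on the corresponding end. The bracket of a free end at $w$ commutes with all other factors whose times lie in $I_w$. It can thus be moved to the position $t_w$ in the time-ordered product. After this is done for all free ends, the product depends only on $\xi$.

Integration over the time of a free link produces the factor $\kappa\tau/N=K/N^2$. So there is a positive measure $\nu$ on skeletons such that $\xi$, together with any one of its matchings, has probability $(K/N^2)^{|\mathbf d|/2}\nu(\mathrm d\xi)$.

If $\partial n=\mathbf d$, exactly $\prod_w\mathbf d_w!/n!$ matchings have the current $n$. The first assertion follows, with
$$
W(\mathbf d)\doteq(K/N^2)^{|\mathbf d|/2}\,\nu\{\xi:\mathbf d(\xi)=\mathbf d\}\prod_w\mathbf d_w!\,.
$$

*Step 3: The pair correlation.* By (5), $g(X_u,X_v)=N^{-2}\sum\langle b(\psi)^*b(\varphi)\rangle$, where $\psi$ and $\varphi$ run over the orbitals in $X_u$ and $X_v$. Expand each summand as in (16), with $b(\psi)^*b(\varphi)$ inserted at the time $0=t_u=t_v$. All terms are nonnegative.

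We keep only the terms obtained as follows. Take a skeleton $\xi$ and two of its free ends $(u,\psi)$ and $(v,\varphi)$, which define the insertion. Then match its other free ends along edges, with arbitrary allowed times. No term is counted twice, since $\xi$ is recovered by treating the insertion as a link with these two ends.

The argument of Step 2 gives the same trace as before. The only change is that one factor $K/N^2$ is replaced by $N^{-2}$. If $\partial n=\mathbf d-\mathbf 1_u-\mathbf 1_v$, the number of choices of the two ends and of a matching with current $n$ is again $\prod_w\mathbf d_w!/n!$. This proves (18). ∎

### 5.3 Peierls Estimate in Space-Time

**Proposition 5.4 (Abundance of free links).** Let $\eta\doteq CK^2(r^{-1}+r^d/N)$, with a suitable constant $C$. If $\gamma$ is small and $\eta\leq1$, then for every set $S$ of edges and every $k\in\mathbb N$,
$$
\mathbb P(\bar n_e\leq k\ \ \forall e\in S)\leq\big(2^k\mathrm e^{-c_*K/4}\big)^{|S|},\qquad\mathbb P(n_e\neq\bar n_e\ \ \forall e\in S)\leq\eta^{\lceil|S|/C\rceil}. \tag{19}
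$$
Consequently, given $k$ and $\delta>0$, if $K$ is large, then $r$ is large, and then $\gamma$ is small, we have
$$
\mathbb P(n_e\leq k\ \ \forall e\in S)\leq\delta^{|S|}\qquad\text{for all }S.
$$

*Proof. Step 1: The first bound.* Replace $\varrho$ by $\varrho-1/4$ in all terms of type (a) on the edges of $S$. This multiplies the weight by a factor in $[1/2,1]$ for each link on $S$. The first probability in (19) is therefore at most $2^{k|S|}Z'/Z$, where $Z'$ is the modified partition function.

Let $S_i$ be the set of $e\in S$ with $I_e=[i\tau,(i+1)\tau)$. By (5), $Z'$ is the trace of the time-ordered exponential in which $H$ is replaced, on this interval, by $H+V_i$, where
$$
V_i\doteq\frac{\kappa N}4\sum_{\{u,v\}\in S_i,\ u\text{ even}}B_{X_u}^*B_{X_v}.
$$
We have $H+\operatorname{Re}V_i=H_J$ for an admissible $J$. By (6) and Proposition 5.2,
$$
F(H+\operatorname{Re}V_i)-F(H)\geq\kappa Nc_*|S_i|/4 .
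$$
Since $\tau\kappa N=K$, inequality (8) gives $Z'/Z\leq\exp(-c_*K|S|/4)$.

*Step 2: The second bound.* At any time, the terms whose support contains a given orbital $\psi$ have total norm at most
$$
Cr^d+\frac{4N}\kappa\sum_\varphi h_{\psi\varphi}^2 ,
$$
where $\varphi$ runs over the orbitals of the other blocks. When $\psi$ runs over a cell, $\sum_{\psi,\varphi}h_{\psi\varphi}^2$ equals the sum of $h(x-y)^2$ over $x$ in the cell and $y$ outside the block of $x$. This sum is at most $CN/r$.

The links on $e$ with a given end have total norm at most $2\kappa$. A *witness* for $e$ is a pair consisting of a link on $e$ and an event obstructing it. The product of the two norms, summed and integrated over all witnesses for $e$, is thus at most
$$
2\cdot2\kappa\tau\cdot2\tau\,\big(CNr^d+CN^2/r\big)\leq\eta .
$$

All supports have diameter at most $C\ell$, and all windows have length $2\tau$. So a witness for $e$ can share an event with witnesses for only boundedly many other edges. Choose a subset of at least $|S|/C$ edges of $S$ for which no such sharing is possible. By (17), the probability that each of them has a witness is at most $\eta^{\lceil|S|/C\rceil}$.

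*Step 3: Conclusion.* If $n_e\leq k$ on $S$, then at least half of the edges of $S$ satisfy $\bar n_e\leq k$, or at least half satisfy $n_e\neq\bar n_e$. A union bound over the subsets of $S$ finishes the proof. ∎

### 5.4 Off-Diagonal Long-Range Order

We now combine the last two propositions with the second moment inequality of the appendix. For a cell $X$, put
$$
g_2\doteq g(X,X+\ell\mathbf e_1),\qquad g_4\doteq\langle|B_X|^4\rangle .
$$
Note that $g_4\geq g_2^2$.

**Proposition 5.5 (Long-range order of cells).** Let $\varepsilon\in(0,1/4)$. There are $K,r,M_0$ and $\gamma_0$, depending on $\varepsilon$, such that the following holds for $\gamma<\gamma_0$. Let $z\in\mathbb Z^d$ be odd with $M_0\leq|z|\leq L/\ell+3$. If $d=2$, assume also that $|z|\leq\beta$. Then
$$
g(X,X+\ell z)\geq\max\Big\{\frac1{4K},\ \ g_2-10\varepsilon-2\varepsilon^{-2}(g_4-g_2^2)\Big\}. \tag{20}
$$

*Proof. Step 1: Choice of parameters.* Take $k,\delta,M_0$ from Proposition 7.2. Choose $K\geq\varepsilon^{-3}$, then $r$, then $\gamma_0$, so that $\eta\leq\varepsilon$ and the last assertion of Proposition 5.4 holds for $k+2$ and $\delta$.

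By (G3), we can choose an even $u$ and an odd $v$ with
$$
0\in I_u\cap I_v,\qquad|\mathsf c(u)+z/2|\leq2,\qquad\mathsf c(v)=\mathsf c(u)+z .
$$
Their distance $M\doteq|u-v|$ satisfies $|z|/2\leq M\leq|z|+1$. Any $w$ within distance $M^{4/5}$ of the segment $[u,v]$ satisfies
$$
|\mathsf c(w)|\leq|z|/2+2+2M^{4/5},\qquad|\mathsf j(w)|\leq1+3M^{4/5},
$$
and $\mathsf j(w)\in\{0,1\}$ if $d\geq3$. After increasing $M_0$ and decreasing $\gamma_0$, all such $w$ belong to $\mathbb V$, and $M$ exceeds the threshold of Proposition 7.2.

Let $u'\doteq u+\mathbf e_1$. Let $v'\doteq v+\mathbf e_1$ if $d\geq3$, and $v'\doteq v+\mathbf e_2$ if $d=2$. Then $0\in I_{u'}\cap I_{v'}$, and both cells are shifted by $\ell\mathbf e_1$. By symmetry and translation invariance,
$$
g(X_{v'},X_{u'})=g(X_u,X_v)=g(X,X+\ell z).
$$
Propositions 5.3 and 7.2 now give, for every $s>0$,
$$
g(X,X+\ell z)\geq(1-\varepsilon)\frac sK\Big(\mathbb P\big(\min\{n_{uu'},n_{vv'}\}\geq s+1\big)-\varepsilon\Big). \tag{21}
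$$
For $s=k$, the probability is at least $1-2\delta\geq3/4$. This yields the first bound in (20).

*Step 2: Concentration of the number of links.* Let $e$ be $uu'$ or $vv'$. Let $A\doteq B_Y^*B_{Y'}$, where $Y$ and $Y'$ are the cells of the even and odd endpoints of $e$.

In an eigenbasis of $H$, the inequality between weighted arithmetic and geometric means gives
$$
Z^{-1}\big|\operatorname{Tr}(\mathrm e^{-(\beta-t)H}A\,\mathrm e^{-tH}A)\big|\leq\tfrac12\langle A^*A+AA^*\rangle\leq g_4+1/N,\qquad0\leq t\leq\beta .
$$
The last step uses $\|[B_Y,B_Y^*]\|\leq1/N$ and the Cauchy–Schwarz inequality.

Since $\varrho=1+O(\tau)$ and all densities in (17) are nonnegative, we obtain
$$
\mathbb E\,\bar n_e=K(g_2+o(1)),\qquad\mathbb E\,\bar n_e(\bar n_e-1)\leq K^2(g_4+o(1)).
$$
Hence $\mathbb E(\bar n_e/K-g_2)^2\leq g_4-g_2^2+2/K$ for small $\gamma$. By Chebyshev's inequality and (19),
$$
\mathbb P\big(n_e<K(g_2-\varepsilon)\big)\leq3\varepsilon+\varepsilon^{-2}(g_4-g_2^2).
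$$
Taking $s=K(g_2-\varepsilon)-1$ in (21) gives the second bound in (20). If this $s$ is not positive, that bound is trivial. ∎

We can now state the main result.

**Theorem 5.6 (From mean-field superconductivity to ODLRO at finite range).** Let $d\geq2$ and let $H$ be the Hamiltonian (9). Let $\mathcal I\subset[0,\infty)$ be a compact set of temperatures at which the mean-field model is superconducting. Then there are $\gamma_0,c>0$ such that, for all $\gamma<\gamma_0$, $T\in\mathcal I$ and $L\geq L_0(\gamma)$:

(i) If $d\geq3$, then $\langle b_x^*b_y\rangle\geq c$ for all $x,y\in\Lambda_L$.

(ii) If $d=2$, then $\langle b_x^*b_y\rangle\geq c$ whenever $T|x-y|\leq1$. In particular, at $T=0$ the bound holds for all $x,y\in\Lambda_L$.

*Proof.* If $0\in\mathcal I$, the continuity of $\mathfrak g$ allows us to add an interval $[0,T_1]$, with $T_1>0$, to $\mathcal I$. The case $T=0$ then follows by letting $T\to0^+$ at fixed $L$. So let $T>0$, and fix $\varepsilon=1/8$ in Proposition 5.5.

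We may take $x=0$ and $X=\{0,\dots,\ell-1\}^d$. Choose an odd $z$ such that $y$ lies in $X+\ell z$ or in an adjacent cell. Then $|z|\leq|y|/\ell+2$.

If $|z|\geq M_0$, then $|z|\leq|y|$, and Proposition 5.5 gives $g(X,X+\ell z)\geq1/(4K)$. If $|z|<M_0$, a positive lower bound follows from Proposition 5.2 and a bounded number of applications of Lemma 5.1. Two more applications of that lemma bound first $g(y,X)$ and then $g(0,y)$ from below. ∎

### 5.5 Spontaneous Breaking of the Gauge Symmetry

The spontaneous order parameter of the short-range model is
$$
m_\gamma\doteq\max\{|\omega(b_0)|:\omega\in\mathit M_{T,\gamma}\}.
$$
The face $\mathit M_{T,\gamma}$ is gauge-invariant, and a continuous affine functional attains its maximum at an extreme point. So, for each angle $\theta$, there is an ergodic state $\omega_{\gamma,\theta}\in\mathit M_{T,\gamma}$ with $\omega_{\gamma,\theta}(b_0)=m_\gamma\mathrm e^{i\theta}$.

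**Theorem 5.7 (Symmetry breaking and its Kac limit).** Let $d\geq3$ and $T\geq0$, or let $d=2$ and $T=0$. Assume that $\mathfrak g(T)>0$. Let $\omega_\gamma$ be any accumulation point of $\langle\cdot\rangle$ as $L\to\infty$.

(i) There is $c>0$ such that $m_\gamma^2\geq\Delta(\omega_\gamma)\geq c$ for all small $\gamma$. In particular, the finite-range model has a circle of distinct ergodic equilibrium states, none of which is gauge-invariant.

(ii) If the mean-field model has a unique amplitude $m$, then
$$
\lim_{\gamma\to0^+}\Delta(\omega_\gamma)=\lim_{\gamma\to0^+}m_\gamma^2=m^2 .
$$
Moreover, every accumulation point $\omega$ of $(\omega_{\gamma,\theta})$ as $\gamma\to0^+$ belongs to $\Omega_T$ and satisfies $\omega(b_0)=m\,\mathrm e^{i\theta}$.

*Proof.* (i) Theorem 5.6 gives $\Delta(\omega_\gamma)\geq c$. Since $\omega_\gamma$ lies in the closed face $\mathit M_{T,\gamma}$, Equation (2) gives $\Delta(\omega_\gamma)\leq m_\gamma^2$.

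(ii) Fix $\varepsilon$. Inequality (20) passes to the limit $T\to0^+$, if needed, and then to $L\to\infty$. It thus holds for $\omega_\gamma$ and all odd $z$ with $|z|\geq M_0$. By Lemma 4.2 (ii),
$$
\omega_\gamma(B_X^*B_{X+\ell z})\geq m^2-10\varepsilon-o(1),
$$
uniformly in such $z$.

Let $\Lambda$ be a cube made of $(2j)^d$ cells, and let $B'$ and $B''$ be the averages of $b_x$ over its even and odd cells. Then
$$
|B_\Lambda|^2=\tfrac14|B'+B''|^2\geq\operatorname{Re}(B'^*B'').
$$
Letting $j\to\infty$, then $\gamma\to0^+$ and then $\varepsilon\to0^+$, we get $\liminf\Delta(\omega_\gamma)\geq m^2$.

Conversely, every $\omega\in\Omega_T$ satisfies $|\omega(b_0)|^2\leq\Delta(\omega)=m^2$. Lemma 4.2 (i) therefore gives $\limsup m_\gamma\leq m$. Together with (i), this proves both limits. The last assertion follows from Lemma 4.2 (i) and $m_\gamma\to m$. ∎

## 6 Illustration of the General Results: BCS and Hubbard Attractions

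### 6.1 The BCS Model with Finite-Range Pairing

Take $P=0$, which is the model (1). Let $\hat h(p)\doteq\sum_xh(x)\mathrm e^{ip\cdot x}$ be the dispersion relation. We assume that $\hat h$ takes both signs, so that there is a Fermi surface.

For $\rho\in E_1$ and $\zeta\in\mathbb C$,
$$
\mathfrak f_T^\sharp(\rho)\leq\mathfrak f_T^0(\rho)-2\lambda\operatorname{Re}\big(\bar\zeta\rho(b_0)\big)+\lambda|\zeta|^2, \tag{22}
$$
with equality if $\zeta=\rho(b_0)$ and $\Delta(\rho)=|\zeta|^2$. The right-hand side is the free energy density of a quadratic Hamiltonian. By the usual Bogoliubov transformation, its minimum over $\rho$ is
$$
\lambda|\zeta|^2+\int\Big(\hat h-2T\ln\Big(2\cosh\frac{\mathcal E_\zeta}{2T}\Big)\Big)\frac{\mathrm d^dp}{(2\pi)^d},\qquad\mathcal E_\zeta\doteq\sqrt{\hat h^2+\lambda^2|\zeta|^2}. \tag{23}
$$
At $T=0$ the integrand is $\hat h-\mathcal E_\zeta$. For $\zeta\neq0$, the unique minimizer is the quasi-free BCS state $\omega_\zeta^{\mathrm{BCS}}$.

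By (22), if $\omega\in\Omega_T$ is ergodic, then $\zeta=\omega(b_0)$ minimizes (23). The function (23) is strictly convex in $|\zeta|^2$. So the mean-field model has a unique amplitude $m$, and $\mathfrak g(T)>0$ if and only if $m>0$. In that case $m$ solves the gap equation
$$
\lambda\int\frac{\tanh(\mathcal E_m/2T)}{2\mathcal E_m}\,\frac{\mathrm d^dp}{(2\pi)^d}=1. \tag{24}
$$
We have $m>0$ exactly when the left-hand side of (24) exceeds one at $m=0$, that is, when $T$ is below a critical temperature $T_c$.

This temperature is positive for every $\lambda>0$. Indeed, take a segment at whose endpoints $\hat h$ has opposite signs. Every nearby parallel segment contains a zero of the Lipschitz function $\hat h$. Hence $\int|\hat h|^{-1}\mathrm d^dp=\infty$.

**Theorem 6.1 (Superconductivity at arbitrarily weak coupling).** Consider the model (1), with $h$ and $f$ as in Section 3.1 and with $\hat h$ taking both signs. No lower bound on $\lambda=\int f>0$ is imposed.

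(i) For every $d\geq2$ there are $\gamma_0,c>0$ such that, for $\gamma<\gamma_0$ and all large $L$, the ground state satisfies $\langle b_x^*b_y\rangle\geq c$ for all $x,y\in\Lambda_L$.

(ii) For $d\geq3$ and $T_0<T_c$, the same holds at all $T\in[0,T_0]$, with $\gamma_0$ and $c$ independent of $T$.

(iii) At each of these temperatures, as $\gamma\to0^+$, the order parameter $m_\gamma$ tends to the solution $m$ of (24). The symmetry-breaking states $\omega_{\gamma,\theta}$ converge in the weak$^*$ topology to $\omega^{\mathrm{BCS}}_{m\mathrm e^{i\theta}}$.

*Proof.* Assertions (i) and (ii) are Theorem 5.6, and $m_\gamma\to m$ is Theorem 5.7 (ii). By the latter, any accumulation point $\omega$ of $(\omega_{\gamma,\theta})$ minimizes $\mathfrak f_T^\sharp$ and gives equality in (22) for $\zeta=m\mathrm e^{i\theta}$. It therefore minimizes the right-hand side of (22), and so it equals $\omega_\zeta^{\mathrm{BCS}}$. ∎

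### 6.2 Hubbard Attractions

For $P\neq0$, the mean-field model is in general not solvable, but the hypothesis $\mathfrak g(T)>0$ can still be checked. Adding $P$ changes $\mathfrak g$ by at most $2\|P\|$. So Theorem 6.1 (i)–(ii) persists under all sufficiently weak attractions $P$, with a threshold independent of $\gamma$.

For $P$ of arbitrary size, an even product state with $\rho(b_0)=1/2$ gives
$$
\mathfrak g(T)\geq\lambda/4-4\|h\|_1-2\|P\|-T\ln4 .
$$
Hence Theorems 5.6 and 5.7 (i) apply to the attractive Hubbard model with Kac pairing, for every $U\geq0$ and every chemical potential, once $\lambda$ is large enough.

## 7 Appendix

In this section $D\geq3$, and constants depend only on $D$.

### 7.1 Unpredictable Paths

The construction below is a version, with both endpoints fixed, of the multiscale paths of [16, 17].

**Lemma 7.1 (Paths with few encounters).** There is a constant $C$ with the following property. For distinct $u,v\in\mathbb Z^D$ and $M\doteq|u-v|$, there is a random nearest-neighbor walk $\sigma$ from $u$ to $v$ that stays within distance $CM^{3/4}$ of the segment $[u,v]$, and such that two independent copies satisfy
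$$
\mathbf E\exp\Big(\theta\sum_{x\in\sigma_1}\mathrm e^{-\operatorname{dist}(x,\sigma_2)}\Big)\leq1+C\theta,\qquad0\leq\theta\leq1/C .
$$

*Proof.* We may assume that $|v_1-u_1|=M$. Let $\zeta_{p,j}$ be independent and uniform on $[-1,1]^2$. For $0\leq i\leq M$, put
$$
Y_i\doteq\sum_{p\geq0}2^{3p/4}\sum_{1\leq j\leq2^{-p}M-1}\zeta_{p,j}\big(1-|2^{-p}i-j|\big)_+,\qquad z_i\doteq u+\frac iM(v-u)+(0,Y_i,0,\dots,0).
$$
Then $Y_0=Y_M=0$, $|Y_i|\leq CM^{3/4}$ and $|z_{i+1}-z_i|\leq C$. Round the points $z_i$ to lattice points, and join consecutive ones by shortest paths. This defines $\sigma$.

Let primes refer to the second copy. The first coordinates give $|z_i-z_j'|\geq|i-j|$, and hence $|Y_i-Y_i'|\leq C|z_i-z_j'|$ for all $j$. The sum in the lemma is therefore at most $C\sum_{i=0}^My_i$, where $y_i\doteq\mathrm e^{-c|Y_i-Y_i'|}$.

Take $0=i_0<i_1<\dots<i_l<M$, and put $a\doteq\min\{i_l-i_{l-1},\,M-i_l\}$. If $a\geq2$, choose $p$ with $a/4<2^p\leq a/2$, and let $j$ be an integer nearest to $2^{-p}i_l$. The tent function with index $(p,j)$ is at least $1/2$ at $i_l$ and vanishes outside $(i_{l-1},M)$. Integrating first over $\zeta_{p,j}$, we obtain
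$$
\mathbf E(y_{i_1}\cdots y_{i_l})\leq Ca^{-3/2}\,\mathbf E(y_{i_1}\cdots y_{i_{l-1}}).
$$
For $a=1$ this is trivial.

The sum of $a^{-3/2}$ over $i_l$ is bounded. By induction, the sum of $\mathbf E(y_{i_1}\cdots y_{i_l})$ over all such $l$-tuples is at most $C^l$. For small $\theta$, bound the exponential by $\prod_i(1+2C\theta y_i)$ and expand the product. ∎

### 7.2 A Second Moment Inequality for Random Currents

A subset of $\mathbb Z^D$ is *$j$-connected* if it is connected by steps of length at most $j$ in the maximum norm. We use Kesten's boundary-connectivity theorem [21, Theorem 4]:

> Let $A\subset\mathbb Z^D$ be finite and 1-connected. Let $\partial_{\mathrm{ext}}A$ be the set of points at distance one from $A$ that are joined to infinity by a nearest-neighbor path avoiding $A$. Then $\partial_{\mathrm{ext}}A$ is nearest-neighbor connected.

Let $\mathbb V\subset\mathbb Z^D$ be finite. Let $W\geq0$ be any function such that $\mathbb P(n)=W(\partial n)/n!$ is a probability measure on the currents in $\mathbb V$, and define $G$ as in (18).

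**Proposition 7.2 (Long-range order of random currents).** For every $\varepsilon\in(0,1)$ there are $k,M_0\in\mathbb N$ and $\delta\in(0,1/8)$, depending only on $\varepsilon$ and $D$, with the following property. Assume that
$$
\mathbb P(n_e\leq k+2\ \ \forall e\in S)\leq\delta^{|S|}\qquad\text{for all sets }S\text{ of edges}. \tag{25}
$$
Let $u$ be even and $v$ odd, with $M\doteq|u-v|\geq M_0$. Assume that $\mathbb V$ contains all lattice points within distance $M^{4/5}$ of $[u,v]$. Then, for all nearest neighbors $u'$ of $u$ and $v'$ of $v$, and all $s>0$,
$$
\sqrt{G(u,v)G(v',u')}\geq(1-\varepsilon)\,s\,\Big(\mathbb P\big(\min\{n_{uu'},n_{vv'}\}\geq s+1\big)-\varepsilon\Big).
$$

*Proof. Step 1: Good currents.* Let $\mathrm B(n)$ be the set of endpoints of edges with $n_e\leq k$. Define $\hat{\mathrm B}(n)\supseteq\mathrm B(n)$ in the same way with $k+2$. By (25), for every set $A$ of vertices,
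$$
\mathbb P\big(A\subseteq\hat{\mathrm B}(n)\big)\leq\delta_1^{|A|},\qquad\delta_1\doteq2D\sqrt\delta. \tag{26}
$$
Let $\sigma_1,\sigma_2$ be the walks of Lemma 7.1. Let $\hat U_i$ be the union of the 2-connected components of $\hat{\mathrm B}(n)$ that are within distance one of $\sigma_i$. With $C_0\doteq2^{1+3^D}$, put
$$
\Xi(n)\doteq\mathbf E\Big(\mathrm e^{|\sigma_1\cap\sigma_2|/k}\,C_0^{|\hat U_1\cap\hat U_2|}\Big)\geq1 .
$$
Let $\mathcal G$ be the set of currents $n$ such that:

1. $\Xi(n)\leq1+\varepsilon$;
2. no 1-connected component of $\mathrm B(n)$ contains $u$ or $v$, or separates one of them from infinity;
3. every such component that comes within the distance $CM^{3/4}$ of Lemma 7.1 from $[u,v]$ has at most $M^{3/4}$ points;
4. $\min\{n_{uu'},n_{vv'}\}\geq s+1$.

We claim that each of the first three conditions fails with probability at most $\varepsilon/3$, if $k$ and $M_0$ are large and $\delta$ is small.

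At most $C^j$ 2-connected sets with $j$ points contain a given point. A component with $j$ points that violates condition 2 comes within distance $j$ of $u$ or $v$. By (26), conditions 2 and 3 thus fail with probabilities at most
$$
2\sum_{j\geq1}(2j+1)^D(C\delta_1)^j\qquad\text{and}\qquad CM^D(C\delta_1)^{M^{3/4}} .
$$

For condition 1, fix $\sigma_1$ and $\sigma_2$. The set $\hat U_1\cap\hat U_2$ is a disjoint union of 2-connected subsets $A$ of $\hat{\mathrm B}(n)$, each within distance one of both walks. Summing (26) over all such families, we get
$$
\mathbb E\,C_0^{|\hat U_1\cap\hat U_2|}\leq\exp\sum_A(C_0\delta_1)^{|A|}.
$$
If such an $A$ is within distance one of $x\in\sigma_1$, then $\operatorname{dist}(x,\sigma_2)\leq2|A|$. For small $\delta$, the last sum is therefore at most $C\delta_1\sum_{x\in\sigma_1}\mathrm e^{-\operatorname{dist}(x,\sigma_2)}$. Lemma 7.1 gives $\mathbb E\,\Xi\leq1+C(1/k+\delta_1)$, and Markov's inequality for $\Xi-1$ proves the claim. Thus
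$$
\mathbb P(\mathcal G)\geq\mathbb P\big(\min\{n_{uu'},n_{vv'}\}\geq s+1\big)-\varepsilon. \tag{27}
$$

*Step 2: Detours.* For $n\in\mathcal G$ and a walk $\sigma$, let $U$ be the union of the 1-connected components of $\mathrm B(n)$ that meet $\sigma$. Let $\Sigma$ be the set of points outside $U$ that lie on $\sigma$ or at distance one from $U$. It is disjoint from $\mathrm B(n)$. By condition 3, it lies in $\mathbb V$ if $M_0$ is large.

The set $\Sigma$ contains a path from $u$ to $v$. Indeed, follow $\sigma$ until it first meets a component $A$ of $U$. By condition 2, both the preceding vertex and the vertex following the last visit to $A$ lie in $\partial_{\mathrm{ext}}A$. Join them inside $\partial_{\mathrm{ext}}A\subseteq\Sigma$, and continue in the same way.

Let $\pi(\sigma,n)$ be the first simple path from $u$ to $v$ in $\Sigma$, for some fixed ordering of paths. It depends only on $\sigma$ and $U$, and $n_e>k$ on all its edges. Let $\chi(\sigma,n)$ equal $+1,-1,\dots,+1$ on its successive edges, and zero elsewhere. The path has odd length, so $\partial\chi=\mathbf 1_u+\mathbf 1_v$.

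*Step 3: The second moment.* Define
$$
Q(n')\doteq\mathbf E\sum_{n\in\mathcal G}\mathbb P(n)\,\mathbf 1[n-\chi(\sigma,n)=n'] .
$$
Then $\sum_{n'}Q(n')=\mathbb P(\mathcal G)$. By the Cauchy–Schwarz inequality,
$$
\mathbb P(\mathcal G)^2\leq G(u,v)\sum_{n':\,Q(n')>0}\frac{Q(n')^2\,n'!}{W(\partial n'+\mathbf 1_u+\mathbf 1_v)}=G(u,v)\,\mathbf E\sum_{(n_1,n_2)}W(\partial n_1)\frac{n'!}{n_1!\,n_2!}. \tag{28}
$$
The last sum runs over the pairs in $\mathcal G^2$ with $n'\doteq n_1-\chi_1=n_2-\chi_2$. Here $\chi_i$, $\pi_i$ and $U_i$ are associated with $(\sigma_i,n_i)$.

To such a pair we assign the current
$$
n''\doteq n_1+\chi_2=n_2+\chi_1,\qquad\partial n''=\partial n_1+\mathbf 1_u+\mathbf 1_v .
$$
On an edge not common to $\pi_1$ and $\pi_2$, the values of $n'$ and $n''$ are those of $n_1$ and $n_2$, in some order.

On a common edge with equal signs, $n_1$ and $n_2$ have the same value $j>k$, and $n',n''$ have the values $j\pm1$. The ratio of factorials is then $(j-1)!(j+1)!/j!^2\leq1+1/k$. With opposite signs, the ratio is at most one.

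So $n''\geq0$, and
$$
\frac{n'!}{n_1!\,n_2!}\leq\frac{(1+1/k)^{|\pi_1\cap\pi_2|}}{n''!}, \tag{29}
$$
where $|\pi_1\cap\pi_2|$ counts common vertices.

*Step 4: Counting the pairs.* For each $n''$ that occurs, fix a current $n_0\in\mathcal G$ that differs from $n''$ by at most one on every edge. This choice does not depend on the walks. Any pair leading to $n''$ differs from $n_0$ by at most two on every edge. Hence $\mathrm B(n_i)\subseteq\hat{\mathrm B}(n_0)$. Define $\hat U_1$ and $\hat U_2$ from $n_0$, so that $U_i\subseteq\hat U_i$.

Every vertex of $\pi_i$ lies on $\sigma_i$ or at distance one from $U_i$. A common vertex of $\pi_1$ and $\pi_2$ therefore lies in $\sigma_1\cap\sigma_2$, or within distance one of $\hat U_1\cap\hat U_2$. Thus
$$
|\pi_1\cap\pi_2|\leq|\sigma_1\cap\sigma_2|+3^D|\hat U_1\cap\hat U_2|. \tag{30}
$$

For the same reason, $\pi_2$ does not visit $\hat U_1\setminus\hat U_2$. Since $n_1=n''-\chi_2$, the sets $\mathrm B(n_1)$ and $\mathrm B(n'')$ agree there.

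Now fix $n''$, $\sigma_1$ and $\sigma_2$. The set $\mathrm B(n_1)\cap\hat U_1\cap\hat U_2$ then determines $\mathrm B(n_1)\cap\hat U_1$, and hence $U_1$ and $\chi_1$. This determines $n_2=n''-\chi_1$, then $\chi_2$, and finally $n_1$. So at most $2^{|\hat U_1\cap\hat U_2|}$ pairs lead to $n''$.

Combining this count with (28)–(30) and $\Xi(n_0)\leq1+\varepsilon$, we get
$$
\mathbb P(\mathcal G)^2\leq(1+\varepsilon)\,G(u,v)\sum_{n''}\frac{W(\partial n''-\mathbf 1_u-\mathbf 1_v)}{n''!}.
$$

By condition 4, every $n''$ that occurs is at least $s$ on the edges $uu'$ and $vv'$. Lower it by one on these two edges, and call the result $\tilde n$. The map $n''\mapsto\tilde n$ is injective, $n''!\geq s^2\,\tilde n!$, and
$$
\partial n''-\mathbf 1_u-\mathbf 1_v=\partial\tilde n+\mathbf 1_{u'}+\mathbf 1_{v'} .
$$
The last sum is therefore at most $s^{-2}G(v',u')$. Together with (27), this proves the proposition. ∎
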